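# The quantum query complexity of zero-sum games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding an ε-equilibrium of an n×n zero-sum game takes Θ̃(min{n², n/ε, √n/ε²}) quantum queries to the payoff matrix. The best previous upper bound was Õ(√n/ε^{2.5}), and the best previous lower bound was Ω(√(n/ε)) for n ≥ 1/ε. For square games, this settles a problem of Bouland, Getachew, Jin, Sidford and Tian. The algorithms weight the history of gradients so that the resulting Gibbs distributions move little on every time scale.

## 1. The problem and the results

Let $A\in[-1,1]^{m\times n}$ be given by the standard oracle $|i,j,z\rangle\mapsto|i,j,z\oplus A_{ij}\rangle$. Probability vectors $x,y$ form an *ε-equilibrium* if
$$\max_i(Ay)_i-\min_j(A^\top x)_j\le\varepsilon .$$
Let $Q(m,n,\varepsilon)$ be the number of quantum queries needed to output a classical description of an ε-equilibrium with probability at least 2/3. The notation $\tilde O$ hides powers of $\log(mn/\varepsilon)$.

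### Previous results

| Source | Bound |
|---|---|
| Grigoriadis–Khachiyan [1], classical | $\tilde O((m+n)/\varepsilon^2)$ |
| Li–Chakrabarti–Wu [2] | $\tilde O(\sqrt{m+n}/\varepsilon^4)$ and $\Omega(\sqrt{m+n})$ |
| van Apeldoorn–Gilyén [3] | $\tilde O(\sqrt{m+n}/\varepsilon^3)$ |
| Bouland et al. [4] | $\tilde O(\sqrt{m+n}/\varepsilon^{2.5}+\varepsilon^{-3})$ |
| Gao–Ji–Li–Wang [5], stated for operator norm ≤ 1 | $\tilde O(\sqrt{m+n}/\varepsilon^{2.5})$ |
| LAIF [6], November 2026 | $\Omega\big(\sqrt{\max(m,n)\min(m,n,1/\varepsilon)}\big)$ |

Bouland et al. name the optimal query complexity of zero-sum games as a key open problem. In particular, they ask whether the factor $\varepsilon^{-1/2}$ lost against the classical dependence on ε can be removed.

### New results

**Theorem 1.** For all $m,n\ge1$ and $0<\varepsilon\le1/2$,
$$Q(m,n,\varepsilon)=\tilde O\Big(\min\Big\{\frac{m+n}{\varepsilon},\ \frac{\sqrt{m+n}}{\varepsilon^2}\Big\}\Big).$$

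**Theorem 2.** For $m\ge n\ge32$ and $0<\varepsilon\le10^{-5}$,
$$Q(m,n,\varepsilon)=Q(n,m,\varepsilon)=\Omega\Big(\sqrt{m\min\{n,\varepsilon^{-2}\}}\cdot\min\{n,\varepsilon^{-1}\}\Big).$$

Together with the trivial bound $mn$, these give the following.

**Corollary.** For $n\ge32$ and $\varepsilon\le10^{-5}$,
$$Q(n,n,\varepsilon)=\tilde\Theta\big(\min\{n^2,\ n/\varepsilon,\ \sqrt n/\varepsilon^2\}\big).$$
For such ε, also $Q(m,n,\varepsilon)=\tilde\Theta(\sqrt{m+n}/\varepsilon^2)$ whenever $\min(m,n)\ge\varepsilon^{-2}$.

### Where the ideas come from

Our starting point is the work of Kim, Yamamoto, Oko, Yang and Suzuki [7] on mean-field Langevin dynamics. They drive both players by a weighted average of all past gradients, so that the Gibbs distribution moves slowly enough for a sampler to track it. They bound the duality gap with the conjugate function of dual averaging, and analyse the sampler by looking back to an earlier, frozen Gibbs distribution.

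We carry out this plan with quantum search in place of Langevin dynamics. Quantum search is cheapest in large batches, so we must look back on all time scales at once. This calls for different weights (Section 3).

Karmarkar, O'Carroll and Sidford [8] control movement across dyadic time gaps in their work on matrix-vector complexity. Their implicit "prox multi-point" method solves a regularized game in each step. Our iteration is an explicit relative of it that uses one noisy gradient per step. It can also be read as a nested Lookahead method [9].

We also use the estimation of gradient differences [10], rejection sampling from old information [4], batched quantum sampling [5, 11], and randomly shifted phase estimation [12]. Search over majorities was used for linear programming lower bounds in [13].

## 2. Preliminaries

We quote four published results.

**(F1)** [14, Theorem 14]. Suppose a unitary, on input $|i\rangle$, sets a flag qubit with probability $\phi_i$. Then $|i\rangle\mapsto e^{\mathrm i\phi_i}|i\rangle$ can be implemented to error δ with $O(\log(1/\delta))$ uses of the unitary and its inverse.

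**(F2)** [15]. Suppose a unitary circuit accepts with probability $q$. Then $O(M)$ uses give an estimate of $q$ with error at most $2\pi\sqrt q/M+\pi^2/M^2$, with probability at least $8/\pi^2$. If $q>0$, an expected $O(1/\sqrt q)$ uses give a sample of its output conditioned on acceptance.

**(F3)** [16]. Let a nonempty relation between 0-inputs and 1-inputs of a partial function $f$ give every input at least $\mu$ partners. Let $l_{z,i}$ count the partners of $z$ that differ from it at position $i$. Suppose $l_{z,i}l_{z',i}\le l$ whenever partners $z,z'$ differ at $i$. Then computing $f$ with bounded error takes $\Omega(\mu/\sqrt l)$ quantum queries.

**(F4)** [17, Theorem 1.1 with δ = 3/4]. Computing $k$ instances of a partial function $f$, with success probability at least $(3/4)^{k/2}$ on every input, takes at least $\frac{k\ln(9/8)}{8000}Q_{1/4}(f)$ queries. Here $Q_{1/4}(f)$ is the quantum query complexity of $f$ with error 1/4.

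**Reduction to symmetric games.** For a skew-symmetric $G\in[-1,1]^{N\times N}$ and a probability vector $z$, put $\operatorname{gap}(z)=\max_i(Gz)_i$. This is nonnegative because $z^\top Gz=0$.

Given $A$, let $A'_{ij}=(A_{ij}+3)/4\in[\frac12,1]$, let $N=m+n+1$, and use the standard symmetrization
$$G=\begin{pmatrix}0&A'&-\mathbf 1\\-A'^\top&0&\mathbf 1\\ \mathbf 1^\top&-\mathbf 1^\top&0\end{pmatrix}.$$
Suppose $z=(x,y,\tau)$ has gap at most $\varepsilon'=\varepsilon/120$. With $X=\|x\|_1$ and $Y=\|y\|_1$, this says
$$A'y\le(\tau+\varepsilon')\mathbf 1,\qquad A'^\top x\ge(\tau-\varepsilon')\mathbf 1,\qquad X-Y\le\varepsilon'.$$
Thus $Y\le2(\tau+\varepsilon')$ and $X\ge\tau-\varepsilon'$. From $1=X+Y+\tau\le5\tau+5\varepsilon'$ we get $\tau\geq 1/5-\varepsilon'$, and then $Y\ge\tau-2\varepsilon'\ge1/10$. The duality gap of $(x/X,y/Y)$ for $A'$ is at most
$$\frac{\tau+\varepsilon'}Y-\frac{\tau-\varepsilon'}X=\frac{2\varepsilon'}Y+\frac{\tau-\varepsilon'}X\cdot\frac{X-Y}Y\le30\varepsilon'.$$
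So this pair is an ε-equilibrium of $A$. It therefore suffices to find $z$ with $\operatorname{gap}(z)\le\varepsilon'$.

**Parameters.** Let $T\ge64$ be the least power of two such that, with $D=1+\log_2T$,
$$3D\ln N/T\le\varepsilon'/10. \tag{1}$$
Then $T=\tilde O(1/\varepsilon)$, $D\ge7$ and $N\ge3$.

## 3. Dual averaging with dyadic weights

Let $\Phi(\theta)=\ln\sum_ie^{\theta(i)}$. Given vectors $g_0,\dots,g_{T-1}\in\mathbb R^N$, set $\theta_0=0$ and define $\theta_1,\dots,\theta_T$ by
$$\sum_{L\mid t}(\theta_t-\theta_{t-L})=\tfrac12\,g_{t-1}. \tag{2}$$
Here and below, $L$ ranges over powers of two, including 1. The Gibbs distributions are
$$p_t(i)=e^{\theta_t(i)-\Phi(\theta_t)}.$$

For $t\ge1$, let $L_t$ be the largest power of two dividing $t$, and put $t'=t-L_t$. Summing (2) over the times $t'+1,\dots,t$ gives
$$\theta_t=\theta_{t'}+\frac1{2(1+\log_2L_t)}\sum_{s=t'}^{t-1}g_s. \tag{3}$$
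So $\theta_t$ is a weighted sum of all past gradients. The binary expansion of $t$ cuts the past into blocks, and longer blocks receive slightly smaller weights.

A *dyadic interval* is an interval $I=[t-L,t]\subseteq[0,T]$ with $L\mid t$. Define
$$\kappa(I)=\mathrm{KL}(p_t\,\|\,p_{t-L}),\qquad \mathcal E=\sum_{I\text{ dyadic}}\kappa(I).$$
Pinsker's inequality gives $\|p_t-p_{t-L}\|_1^2\le2\kappa(I)$. The next lemma controls both the gap and the total movement $\mathcal E$ over all scales.

**Lemma 3.** For any $g_0,\dots,g_{T-1}$, put $r_t=g_t-Gp_t$. Then
$$\max_i\sum_{t<T}g_t(i)+\mathcal E\ \le\ 2D\ln N+1+\sum_{t<T}\langle r_t,p_{t+1}\rangle .$$

*Proof.* By (3), $2D\theta_T=\sum_{t<T}g_t$. By the definition of $p_t$,
$$\langle p_t,\theta_t-\theta_s\rangle=\Phi(\theta_t)-\Phi(\theta_s)+\mathrm{KL}(p_t\|p_s).$$
Take the inner product of (2) with $2p_t$ and sum over $t$. For each of the $D$ values of $L$, the Φ terms telescope. Hence
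$$2D(\Phi(\theta_T)-\ln N)+2\mathcal E=\sum_{t<T}\langle Gp_t,p_{t+1}\rangle+\sum_{t<T}\langle r_t,p_{t+1}\rangle. \tag{4}$$

Put $\omega(u,v)=\langle Gu,v\rangle$ and $S_L=\sum_{1\le t\le T,\ L\mid t}\omega(p_{t-L},p_t)$. Since $\omega(v,v)=0$,
$$\omega(u,v)+\omega(v,w)-\omega(u,w)=\omega(v-u,w-v)\le\tfrac12\|v-u\|_1^2+\tfrac12\|w-v\|_1^2 .$$
Apply this at the endpoints and midpoint of each dyadic interval of length $2L$. By Pinsker's inequality,
$$S_L-S_{2L}\le\sum_{|I|=L}\kappa(I).$$
Also $S_T\le1$. So the first sum on the right of (4), which is $S_1$, is at most $1+\mathcal E$. The lemma follows from $\Phi(\theta_T)\ge\max_i\theta_T(i)$. ∎

**Blocks and chains.** Set $L_0=T$. For $0\le s<T$, let $B_s=\{s,\dots,s+L_s-1\}$. For $0\le t<T$, let
$$\mathcal C(t)=\{s:t\in B_s\}=\{t,t',t'',\dots,0\}.$$
This chain arises by deleting the binary ones of $t$, lowest first. It has at most $D$ elements, so
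$$\sum_{s<T}L_s=\sum_{t<T}|\mathcal C(t)|\le DT. \tag{5}$$

## 4. Three quantum subroutines

An error is *negligible* if it is at most $(NT)^{-C}$, where the constant $C$ can be taken as large as we wish without changing the $\tilde O$ bounds.

**Lemma 4 (evaluation).** For a known $a\in\mathbb R^N$ and $\sigma>0$, there is a procedure $\mathrm{Eval}(a,i,\sigma)$ that uses $\tilde O(1+\|a\|_1/\sigma)$ queries. Up to negligible total variation error, it outputs $(Ga)_i+\xi$, where the law of ξ is symmetric, is supported on $[-\sigma,\sigma]$, and does not depend on $i$.

There is also a unitary version with input $|i\rangle$ and the same cost. Its output is within σ of $(Ga)_i$ except with negligible probability.

*Proof.* If $a=0$, output 0. Otherwise we may assume $\sigma\le\|a\|_1$. Prepare $\sum_j\sqrt{|a_j|/\|a\|_1}\,|j\rangle$ and set a flag with probability $(1+\operatorname{sgn}(a_j)G_{ij})/2$. This takes $O(1)$ queries, and the total flag probability is
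$$\phi=\frac12+\frac{(Ga)_i}{2\|a\|_1}\in[0,1].$$
By (F1), we can apply the phase $e^{\mathrm i\phi}$ with negligible error.

Let $\rho=\sigma/(6\|a\|_1)$, and let $M$ be the least power of two with $M\ge4\pi/\rho$. Choose a uniform angle β, run $M$-point phase estimation on $e^{\mathrm i(\phi+\beta)}$, and subtract β from the result.

Given β, the error ζ lies on the grid $\frac{2\pi}M\mathbb Z-\phi-\beta$ modulo $2\pi$, with probabilities $\sin^2(M\zeta/2)/(M^2\sin^2(\zeta/2))$. The offset of the grid is uniform. So $\zeta\in(-\pi,\pi]$ has density
$$\frac{\sin^2(M\zeta/2)}{2\pi M\sin^2(\zeta/2)}.$$
This density is symmetric and independent of φ. It gives $\Pr(|\zeta|>\rho)\le\pi/(M\rho)\le1/4$.

Repeat $O(\log(NT))$ times. Choose uniformly among the results that lie within circular distance $2\rho$ of a strict majority of the results. If there are none, choose uniformly among all results. This rule commutes with rotations and reflections of the circle, so the law of the chosen error is still symmetric and independent of φ.

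Except with negligible probability, a strict majority of the errors are at most ρ in absolute value. The chosen error is then at most $3\rho\le1/2$. In that case there is no wrap-around, and rescaling estimates $(Ga)_i$ to within σ. Let ξ be the rescaled error, conditioned on the chosen error being at most $3\rho$ in absolute value.

For the unitary version take $\beta=0$. Each run is within $2\pi/M\le\rho$ of φ with probability at least $8/\pi^2$, and the same majority argument applies. ∎

**Lemma 5 (normalization).** Suppose $\|a\|_1\le T$ and $0<\gamma\le1$. Then $\Phi(Ga)$ can be estimated to within γ, with negligible failure probability, using $\tilde O(\sqrt N\,T/\gamma^2)$ queries.

*Proof.* Write $\Phi=\Phi(Ga)$. For a guess $c$, consider the circuit that picks a uniform $i$, computes an estimate $z$ of $(Ga)_i$ to within $\gamma/4$, and accepts with probability $\min\{1,e^{z-c}\}$.

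Up to negligible error, its acceptance probability is at least $1/N$ if $c\le\Phi-\gamma/2$. It is at most $e^{-\gamma/4}/N$ if $c\ge\Phi+\gamma/2$. By (F2), $\tilde O(\sqrt N/\gamma)$ uses distinguish these two cases.

Bisect the interval $[-T,T+\ln N]$ with this test. The lower endpoint stays at most $\Phi+\gamma/2$, and the upper endpoint stays at least $\Phi-\gamma/2$. When they are within $\gamma/2$ of each other, output the lower one. ∎

**Lemma 6 (listing).** Let $K\subseteq K^+\subseteq[N]$ be unknown sets. Suppose a unitary test accepts each $i\in K$ with probability at least 1/2, and each $i\notin K^+$ with negligible probability. Then, except with negligible probability, we can find a set $S$ with $K\subseteq S\subseteq K^+$ using the test $\tilde O(\sqrt{N(1+|K^+|)})$ times.

*Proof.* Add a dummy index that is always accepted. Let $\alpha_i$ be the acceptance probabilities and let $\alpha=\sum_i\alpha_i$. Then $1\le\alpha\le|K^+|+2$.

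On a uniform index, the test accepts with probability $\alpha/(N+1)$. By (F2), $\tilde O(\sqrt N)$ uses determine α within a factor of 2. Also, $\tilde O(\sqrt{N/\alpha})$ uses produce an index with law $\alpha_i/\alpha$.

Draw $\Theta(\alpha\log(NT))$ such indices and discard the dummy. Except with negligible probability, every element of $K$ appears and no element outside $K^+$ appears. ∎

**Idealized runs.** Our algorithms make $\operatorname{poly}(N,T)$ calls to these subroutines and keep only classical data between calls. We analyse the *idealized run*, in which the output law of each call is replaced by a negligibly different one that meets its specification exactly. Coupling the calls one at a time shows that the real and idealized runs agree with probability at least 0.99.

## 5. An algorithm with Õ(N/ε) queries

This algorithm stores $\theta_t$ and $p_t$ explicitly. Put $\Delta_0=p_0$, and $\Delta_s=p_s-p_{s'}$ for $s\ge1$. In round $s=0,\dots,T-1$:

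1. For every $i$, compute $d_s(i)=\mathrm{Eval}(\Delta_s,i,\sigma_s)$, where $\sigma_s=\|\Delta_s\|_1/(4DL_s)$. If $\Delta_s=0$, set $d_s=0$.
2. Set $g_s=\sum_{v\in\mathcal C(s)}d_v$ and compute $\theta_{s+1}$ from (2).

Output $\bar p=\frac1T\sum_{t<T}p_t$.

Round $s$ costs $\tilde O(NL_s)$ queries. By (5), the total is $\tilde O(NT)$.

**Proposition 7.** In the idealized run, $\mathbb E\operatorname{gap}(\bar p)\le3D\ln N/T$.

*Proof.* Write $d_s=G\Delta_s+\xi_s$. Given the rounds before $s$, the vector $p_s$ is determined, $\xi_s$ has mean zero, and $\|\xi_s\|_\infty\le\sigma_s$. The vectors $\Delta_s$ with $s\in\mathcal C(t)$ sum to $p_t$, so $r_t=\sum_{s\in\mathcal C(t)}\xi_s$. Lemma 3 gives
$$T\operatorname{gap}(\bar p)+\mathcal E\le2D\ln N+1+W,\qquad W=\max_i\sum_{s<T}\sum_{t\in B_s}\langle\xi_s,p_{t+1}-e_i\rangle. \tag{6}$$
Define
$$M_i=\sum_{s<T}L_s\langle\xi_s,p_s-e_i\rangle,\qquad \rho_s=\max_{s\le t\le s+L_s}\|p_t-p_s\|_1 .$$
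Then
$$W\le\max_iM_i+\frac1{4D}\sum_s\|\Delta_s\|_1\rho_s. \tag{7}$$
The intervals $[s',s]$ are distinct and dyadic, so $\sum_s\|\Delta_s\|_1^2\le1+2\mathcal E$.

*The second term of (7).* For $s\le t\le s+L_s$, the interval $[s,t]$ splits into at most $D$ dyadic intervals. The Cauchy–Schwarz and Pinsker inequalities give
$$\rho_s^2\le2D\sum_{I\subseteq[s,s+L_s]}\kappa(I).$$
The intervals $[s,s+L_s]$ are distinct and dyadic, so any given $I$ lies in at most $D$ of them. Hence $\sum_s\rho_s^2\le2D^2\mathcal E$. By Cauchy–Schwarz again, the second term of (7) is at most $\frac14(1+2\mathcal E)$.

*The first term of (7).* Each $M_i$ is a sum of martingale differences, bounded by the predictable quantities $b_s=\|\Delta_s\|_1/(2D)$. Hoeffding's lemma gives $\mathbb E\exp(M_i-\frac12\sum_sb_s^2)\le1$. Summing over $i$ and applying Jensen's inequality,
$$\mathbb E\max_iM_i\le\ln N+\tfrac12\mathbb E\sum_sb_s^2\le\ln N+\tfrac18(1+2\,\mathbb E\mathcal E).$$

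Therefore $\mathbb EW\le\ln N+\frac38+\frac34\mathbb E\mathcal E$. The variable $\mathcal E$ is bounded because the $g_t$ are, so the last term can be absorbed into the left side of (6). This leaves
$$T\,\mathbb E\operatorname{gap}(\bar p)\le(2D+1)\ln N+\tfrac{11}8\le3D\ln N. \qquad∎$$

By (1) and Markov's inequality, the idealized run has gap at most $\varepsilon'$ with probability at least 0.9. So the real algorithm succeeds with probability more than 2/3.

## 6. An algorithm with Õ(√N/ε² + 1/ε³) queries

Now we take $g_t=G\hat p_t$, where $\hat p_t$ is the empirical distribution of $T$ independent samples from $p_t$. By (3), $\theta_t=Ga_t$ for a known vector $a_t$ with $\|a_t\|_1\le T/2$. We store only $a_t$. The output is $\hat p=\frac1T\sum_{t<T}\hat p_t$.

It remains to draw the samples cheaply. We fix the randomness of all rounds in advance. At time $s$, we search for the indices that may be sampled during $B_s$, but only among those whose probability has grown since time $s'$. Earlier searches cover the rest.

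### 6.1 The sampler

Let $\gamma=1/(16D)$. Let $\Pi_0,\dots,\Pi_{T-1}$ be independent Poisson processes on $[N]\times(0,\infty)$, each with rate $4T$ on every half-line. They do not depend on $G$, so reading them costs no queries. Put
$$u_s(i)=\min\{u:(i,u)\in\Pi_t\text{ for some }t\in B_s\}.$$
Let $R_0=R_0^+=[N]$. For $s\ge1$, let
$$R_s=\{i:p_s(i)\ge e^{1/D}p_{s'}(i)\},\qquad R_s^+=\{i:p_s(i)\ge e^{1/(2D)}p_{s'}(i)\}.$$
Finally, let
$$K_s=\{i\in R_s:u_s(i)\le4p_s(i)\},\qquad K_s^+=\{i\in R_s^+:u_s(i)\le16p_s(i)\}.$$

Round $s=0,\dots,T-1$ has four steps.

1. **Normalize.** Use Lemma 5 to compute $c_s$ with $|c_s-\Phi(\theta_s)|\le\gamma$. From now on, one evaluation yields an estimate $\tilde p_s(i)=\exp(\mathrm{Eval}(a_s,i,\gamma)-c_s)$ within a factor $e^{2\gamma}<2$ of $p_s(i)$.

2. **Search.** Apply Lemma 6 to the test
$$u_s(i)\le8\tilde p_s(i)\quad\text{and}\quad\ln\frac{\tilde p_s(i)}{\tilde p_{s'}(i)}\ge\frac3{4D},$$
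omitting the second condition when $s=0$. The log-ratio has error at most $4\gamma=1/(4D)$. So, up to negligible error, the test accepts on $K_s$ and rejects outside $K_s^+$. We obtain a set $S_s$ with $K_s\subseteq S_s\subseteq K_s^+$.

3. **Register.** For each $i\in S_s$, compute a fresh estimate $\tilde p_s(i)$. Register every point $(i,u)\in\Pi_t$ with $t\in B_s$ and $u\le8\tilde p_s(i)$.

4. **Sample.** For each point $(i,u)$ of $\Pi_s$ registered in this or an earlier round, compute a fresh estimate $\tilde p_s(i)$. Accept the point if $u\le\tilde p_s(i)$. Choose $T$ accepted points uniformly without replacement, and let $\hat p_s$ be the empirical distribution of their indices. Compute $a_{s+1}$ from (3).

If fewer than $T$ points are accepted, the real algorithm fails. In the idealized run, we instead supply $T$ fresh samples from $p_s$.

### 6.2 Correctness

**Lemma 8.** In the idealized run, every point $(i,u)\in\Pi_t$ with $u\le e^{2\gamma}p_t(i)$ is registered before step 4 of round $t$.

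*Proof.* Let $s$ be the largest element of $\mathcal C(t)$ with $i\in R_s$. It exists because $R_0=[N]$. The chain from $s$ to $t$ has at most $D-1$ links, and along each the probability of $i$ grows by a factor less than $e^{1/D}$. Therefore
$$u_s(i)\le u\le e^{2\gamma+(D-1)/D}p_s(i)\le4p_s(i).$$
So $i\in K_s\subseteq S_s$. Since $4p_s(i)\le8\tilde p_s(i)$, the point is registered in round $s$. ∎

A point with $u>e^{2\gamma}p_t(i)$ could never be accepted. By Lemma 8, step 4 therefore behaves exactly as if it tested every point of $\Pi_t$.

To make the independence explicit, give each point of each $\Pi_t$ an independent seed that determines its evaluation noise in step 4. Give each round further independent seeds for step 1 and for the choice of its $T$ samples. Let $\mathcal F_t$ be generated by $\Pi_0,\dots,\Pi_{t-1}$ and the seeds of these rounds.

By induction and Lemma 8, $a_0,\dots,a_t$ are $\mathcal F_t$-measurable, whatever the outcomes of steps 2 and 3. The processes $\Pi_t,\Pi_{t+1},\dots$ are independent of $\mathcal F_t$. Thus reading the future processes during a search does not affect the trajectory.

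**Lemma 9.** Given $\mathcal F_t$, the $T$ samples of round $t$ in the idealized run are independent with law $p_t$. The probability that some round accepts fewer than $T$ points is less than 0.01.

*Proof.* Condition also on $c_t$. A point $(i,u)$ is accepted exactly when $u\le e^{\theta_t(i)+\xi-c_t}$. By Lemma 4, the law of ξ does not depend on $i$. By Poisson thinning, the numbers of accepted points at the different indices are independent Poisson variables with means $\lambda p_t(i)$, where
$$\lambda=4T\,e^{\Phi(\theta_t)-c_t}\,\mathbb Ee^{\xi}\ge4Te^{-2\gamma}\ge2T.$$
Given their total number, the accepted indices in random order are therefore independent with law $p_t$. By the Chernoff bound, the total is less than $T$ with probability at most $e^{-T/4}$. Finally, $Te^{-T/4}<0.01$ for $T\ge64$. ∎

**Proposition 10.** In the idealized run, $\mathbb E[T\operatorname{gap}(\hat p)+\mathcal E/2]\le3D\ln N$.

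*Proof.* Here $r_t=G(\hat p_t-p_t)$. Lemma 9 gives $\mathbb E\langle r_t,p_t\rangle=0$. Hoeffding's inequality gives
$$\mathbb E\|r_t\|_\infty^2\le\int_0^\infty\min\{1,2Ne^{-Ty/2}\}\,dy=\frac{2(1+\ln 2N)}T.$$
Also,
$$\langle r_t,p_{t+1}-p_t\rangle\le\|r_t\|_\infty^2+\tfrac14\|p_{t+1}-p_t\|_1^2\le\|r_t\|_\infty^2+\tfrac12\kappa([t,t+1]).$$
Since $\sum_tg_t=TG\hat p$, Lemma 3 bounds the stated expectation by $2D\ln N+3+2\ln2N\le3D\ln N$. ∎

### 6.3 Cost

Let $Y_s$ count the triples $(t,i,u)$ with
$$t\in B_s,\qquad (i,u)\in\Pi_t,\qquad i\in R_s^+,\qquad u\le16p_s(i).$$
Then $|K_s^+|\le Y_s$, and at most $Y_s$ points are registered in round $s$. Each registered point is tested once in step 4, and each evaluation costs $\tilde O(T)$ queries. By Lemmas 5 and 6, the total number of queries is
$$\tilde O(T)\cdot\sum_{s<T}\Big(\sqrt{N(1+Y_s)}+Y_s\Big). \tag{8}$$

Both $p_s$ and $R_s^+$ are $\mathcal F_s$-measurable, so
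$$\mathbb E[Y_s\mid\mathcal F_s]=64\,T L_s\,p_s(R_s^+).$$
To bound this mass, let $\psi(x)=x-1+e^{-x}$. This function is nonnegative, increasing for $x\ge0$, and at least $x^2/3$ on $[0,1]$. For $s\ge1$,
$$\kappa([s',s])=\sum_ip_s(i)\,\psi\Big(\ln\frac{p_s(i)}{p_{s'}(i)}\Big)\ge\frac{p_s(R_s^+)}{12D^2}.$$
Put $Z=\sum_sY_s/L_s$. By Proposition 10,
$$\mathbb EZ\le64T(1+12D^2\,\mathbb E\mathcal E)\le Z_0:=64T(1+72D^3\ln N)=\tilde O(T).$$
With probability at least 0.95 we have $Z\le20Z_0$. On this event, (5) and Cauchy–Schwarz give
$$\sum_s\sqrt{Y_s}\le\sqrt{DT\cdot Z}=\tilde O(T),\qquad \sum_sY_s\le TZ=\tilde O(T^2).$$
So (8) is $\tilde O(\sqrt N\,T^2+T^3)$. We stop the algorithm if it exceeds this budget.

The failure probability is at most 0.1 for the gap, 0.05 for the budget, 0.01 for too few accepted points, and 0.01 for the idealization. The total is less than 1/3.

**Proof of Theorem 1.** If $N\le T^2$, use Section 5. Its cost is $\tilde O(NT)$, and $NT\le\sqrt N\,T^2$. If $N>T^2$, use Section 6. Its cost is then $\tilde O(\sqrt N\,T^2)$, and $\sqrt N\,T^2\le NT$. Since $T=\tilde O(1/\varepsilon)$, the theorem follows. ∎

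## 7. The lower bound

We prove Theorem 2. Replacing $A$ by $-A^\top$ shows that $Q(m,n,\varepsilon)=Q(n,m,\varepsilon)$. We build a game in which every near-optimal row strategy reveals the answers to many independent search problems.

Choose the following parameters:

- $k$ is the largest power of two not exceeding $\min\{n/4,\ 10^{-4}\varepsilon^{-2}\}$.
- $d$ is the largest power of two not exceeding $\min\{n/4,\ 10^{-4}\varepsilon^{-1}\}$.
- $\ell$ is the largest even integer not exceeding $m/k-2$.

Then $8\le d\le k$ and $\ell\ge\max\{2,m/(3k)\}$. It suffices to prove a lower bound of $\Omega(kd\sqrt\ell)$.

### 7.1 The search problem

An instance is a matrix in $\{\pm1\}^{\ell\times d}$. Exactly one row, called *good*, has sum 0. All other rows are *bad* and have sum −2. Let $f$ indicate whether the good row is in the first half of the rows.

**Lemma 11.** $Q_{1/4}(f)=\Omega(d\sqrt\ell)$.

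*Proof.* Form a partner of an instance by making two changes:

- Change a $+1$ in the good row to $-1$. There are $\mu_1=d/2$ choices.
- Change a $-1$ in a row of the other half to $+1$. There are $\mu_2=(\ell/2)(d/2+1)$ choices.

This relation is symmetric and changes $f$. Every instance has $\mu_1\mu_2$ partners.

Consider a position where two partners differ. In one of them it holds a $+1$ of the good row, which $\mu_2$ of that instance's partners change. In the other it holds a $-1$ of a bad row, which $\mu_1$ of that instance's partners change. So (F3) gives the bound $\Omega(\sqrt{\mu_1\mu_2})=\Omega(d\sqrt\ell)$. ∎

### 7.2 The game

Take $k$ instances $z^1,\dots,z^k$. Apply an independent, uniformly random cyclic shift to the columns of each. This does not change which rows are good.

Let $h$ range over the $d-1$ nonconstant rows of the Sylvester–Hadamard matrix of order $d$. Let χ range over the $k-1$ nonconstant rows of the one of order $k$. With $a\in[k]$, $b\in[\ell]$, $j\in[d]$ and signs $\sigma,\sigma'\in\{\pm1\}$, the payoffs are:

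| | position column $j$ | balance column $(\chi,\sigma')$ | mass column |
|---|---|---|---|
| data row $(a,b)$ | $z^a_{bj}/4$ | $\sigma'\chi(a)$ | $+1$ |
| correction row $(h,\sigma)$ | $\sigma h(j)$ | $0$ | $-1$ |

There are at most $k(\ell+2)\le m$ rows and at most $3k\le n$ columns. Pad to size $m\times n$ by duplicating rows and columns, and merge duplicates in the output. One query to the game costs $O(1)$ queries to the instances.

**Lemma 12.** With probability at least 15/16 over the shifts, the value of the game is nonnegative.

*Proof.* Let $v\in\mathbb R^d$ be the average of the $k$ shifted good rows. These rows are independent, have mean zero, and have squared norm $d$. So $\mathbb E\|v\|_2^2=d/k\le1$, and $\|v\|_2\le4$ with probability at least 15/16. Assume that this holds.

Since $v\perp\mathbf 1$, we can write $v=\sum_h\hat v_hh$. Then
$$\sum_h|\hat v_h|\le\sqrt d\,\|\hat v\|_2=\|v\|_2\le4.$$

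Put mass $1/(2k)$ on each good data row. This contributes $v/8$ to the position columns. Cancel it by putting mass $|\hat v_h|/8$ on the correction row $(h,-\operatorname{sgn}\hat v_h)$ for each $h$. These masses total at most 1/2. Split any remaining mass equally between $(h,+1)$ and $(h,-1)$ for one $h$.

This strategy has payoff 0 against every column. ∎

**Lemma 13.** Suppose a row strategy $x$ has payoff at least $-\varepsilon$ against every column. Then for all but at most $k/100$ values of $a$, the good row is the unique maximizer of $b\mapsto x_{(a,b)}$.

*Proof.* Let $X_a=\sum_bx_{(a,b)}$ and $X=\sum_aX_a$. The mass column gives $2X-1\ge-\varepsilon$, so $X\ge3/8$.

The balance columns give $|\sum_a\chi(a)X_a|\le\varepsilon$ for every nonconstant χ. By Parseval's identity,
$$\sum_a(X_a-X/k)^2\le\varepsilon^2.$$
If $X_a<1/(4k)$, its term in this sum exceeds $1/(64k^2)$. So at most $64k^2\varepsilon^2\le0.0064k$ indices $a$ have $X_a<1/(4k)$.

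Now average the position columns. Good rows and correction rows have average 0, while bad rows have average $-1/(2d)$. So the total mass on bad rows is at most $2d\varepsilon$. Hence at most $16kd\varepsilon\le0.0016k$ instances have mass at least $1/(8k)$ on their bad rows.

In every remaining instance, the good row has mass greater than $1/(8k)$, and the bad rows together have less than that. ∎

### 7.3 Proof of Theorem 2

Run an algorithm for ε-equilibria on this game. By Lemma 12, with probability at least $\frac{15}{16}\cdot\frac23=\frac58$ its row strategy has payoff at least $-\varepsilon$ against every column. By Lemma 13, reading off the heaviest row of each instance then gives $(f(z^1),\dots,f(z^k))$ with at most $k/100$ errors.

Choose a uniformly random subset of $[k]$ among those of size at most $k/100$, and flip the answers in it. There are at most $2^{H(0.01)k}\le2^{0.081k}$ such subsets, where $H$ is the binary entropy. So, on every input, all $k$ answers are correct with probability at least
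$$\tfrac58\,2^{-0.081k}\ge(3/4)^{k/2},$$
using $k\ge8$. By (F4) and Lemma 11, the algorithm makes
$$\Omega(kd\sqrt\ell)=\Omega(d\sqrt{mk})$$
queries. This is the claimed bound. ∎

## 8. Scope

The theorems count queries, and we do not carry out a gate-level analysis. The lower bound concerns finding strategies, which is the problem posed in [4]; estimating only the value of the game may be easier. A gap remains for very unbalanced games with $\min(m,n)\ll\varepsilon^{-2}$. Our sampler uses the movement bound of Lemma 3, so it does not answer the separate question in [4] about Gibbs sampling under arbitrary update sequences.
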